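\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defin}[lem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\let\phi\varphi
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\s}{\mathfrak s}
\newcommand{\vL}{\mathsf L}
\newcommand{\vR}{\mathsf R}
\newcommand{\vB}{\mathsf B}
\newcommand{\vT}{\mathsf T}
\newcommand{\Nab}{N_{(\widehat\alpha,\widehat\beta)}}

\begin{document}

\title{On volumes of filling pairs: sharp bounds in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

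\begin{abstract}
Let $(\alpha,\beta)$ be a filling pair of multicurves on a surface $S$, and let $d$ be the Weil--Petersson distance between the strata where $\alpha$ and $\beta$ are pinched. Cremaschi, Rodr\'iguez-Migueles and Yarmola showed that the volume of $PT(S)\setminus(\widehat\alpha\cup\widehat\beta)$ agrees with $d$ up to multiplicative and additive errors depending on $S$. We prove that this volume lies between $d/C$ and $C\sqrt{|\chi(S)|}\,d$ for an absolute constant $C$, and that both bounds are sharp in every genus, up to the value of $C$. We also remove the dependence on the fiber from Brock's lower bound for volumes of mapping tori. The main tool is an explicit bounded $3$-cocycle that counts the hinge tetrahedra of a veering triangulation.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a connected oriented surface of finite type with $\chi(S)<0$, and $PT(S)$ is its projectivized tangent bundle. The tangent lines to a finite collection $\Gamma$ of essential closed curves form a link $\widehat\Gamma\subset PT(S)$, the \emph{canonical lift} of $\Gamma$. Suppose that the curves are non-parallel, in minimal position and \emph{filling}, so that they cut $S$ into disks and once-punctured disks. Then $N_{\widehat\Gamma}=PT(S)\setminus\widehat\Gamma$ is hyperbolic of finite volume, by Foulon and Hasselblatt \cite{FH}. This paper concerns the case where $\Gamma$ consists of two \emph{multicurves}, each a disjoint union of non-parallel essential simple closed curves.

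For general $\Gamma$, the volume has been bounded above by length \cite{BPS} and by self-intersection number \cite{CR}, and below by counting homotopy classes of arcs \cite{RM,CKMV}. Counting arcs says little about a pair of multicurves $(\alpha,\beta)$. For such a pair, Cremaschi, Rodr\'iguez-Migueles and Yarmola \cite[Theorem A]{CRY} proved that
\[
\tfrac1A\, d_{WP}(\T_\alpha,\T_\beta)-B\le \vol(\Nab)\le A\, d_{WP}(\T_\alpha,\T_\beta)+B .
\]
Here $\T_\gamma$ is the stratum of the Weil--Petersson completion of Teichm\"uller space where $\gamma$ is pinched. The constants $A$ and $B$ depend on $S$ in an unspecified way. The proof of the upper bound loses a factor of two for each complementary disk that is not a square, and the proof of the lower bound inherits the constants of Brock's interpolation argument \cite{Br1}.

\medskip
\noindent{\bf Bounds on filling pairs.} Our main result removes the additive error and finds the dependence on $S$. Its proof does not use the theorem just quoted.

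\begin{mainthm}\label{A}
There is an absolute constant $C$ such that, for every $S$ and every filling pair of multicurves $(\alpha,\beta)$ in minimal position on $S$,
\[
\frac1C\Big(|\chi(S)|+d_{WP}(\T_\alpha,\T_\beta)\Big)\le \vol(\Nab)\le C\sqrt{|\chi(S)|}\; d_{WP}(\T_\alpha,\T_\beta).
\]
\end{mainthm}

Neither coefficient of $d_{WP}$ can be improved by more than an absolute factor, even if additive errors depending on $S$ are allowed.

\begin{mainthm}\label{B}
There is an absolute constant $C$ such that every closed surface $S$ of genus at least two carries two sequences of filling pairs with $d=d_{WP}(\T_\alpha,\T_\beta)\to\infty$, the first satisfying $\vol(\Nab)\le Cd$ and the second satisfying $\vol(\Nab)\ge \frac1C\sqrt{|\chi(S)|}\,d$.
\end{mainthm}

\noindent{\bf Bounds on mapping tori.} Let $\phi$ be a pseudo-Anosov map of $S$, with mapping torus $M_\phi$ and Weil--Petersson translation length $\|\phi\|_{WP}$. Brock \cite{Br2} showed that $\vol(M_\phi)$ and $\|\phi\|_{WP}$ are comparable, with constants depending on $S$. Using work of Schlenker \cite{Sc}, Brock and Bromberg \cite{BB} obtained
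\begin{equation}\label{eq:BB}
\vol(M_\phi)\le 3\sqrt{\tfrac\pi2|\chi(S)|}\;\|\phi\|_{WP};
\end{equation}
see also \cite{KM,Ru} for related work. In the opposite direction, Bridgeman, Brock and Bromberg \cite{BBB} gave an analytic proof of Brock's lower bound for convex cores, again with constants depending on the surface. For mapping tori we show that no such dependence is needed.

\begin{mainthm}\label{C}
There is an absolute constant $C$ such that $\|\phi\|_{WP}\le C\vol(M_\phi)$ for every $S$ and every pseudo-Anosov map $\phi$ of $S$.
\end{mainthm}

\subsection{Hinges in veering triangulations}
Our proofs pass through a combinatorial quantity that takes the place of pants distance. Let $S^\circ$ be $S$ punctured at the singularities of $\phi$, and let $M_\phi^\circ$ be the mapping torus of $\phi|_{S^\circ}$. It carries the \emph{veering triangulation} of Agol \cite{Ag11} and Gu\'eritaud \cite{Gu16}. So does the complement of the singular orbits of any pseudo-Anosov flow without perfect fits. Certain tetrahedra are called \emph{hinges}, or toggles. We write $h(\phi)$ for the number of hinges in $M_\phi^\circ$, and $\|M\|$ for simplicial volume.

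\begin{mainthm}\label{D}
Let $M$ be a closed oriented $3$-manifold carrying a pseudo-Anosov flow with no perfect fits and at least one singular orbit. Then the associated veering triangulation has at most $4\|M\|$ hinges.
\end{mainthm}

It follows that $\vol(M_\phi^\circ)\ge\vol(M_\phi)\ge v_3h(\phi)/4$, where $v_3$ is the volume of a regular ideal tetrahedron. For punctured torus bundles, the bound $v_3h(\phi)$ is proved in \cite[Appendix B]{Gu06}. Worden \cite{Wor} found experimental evidence for a universal lower bound on the volume per hinge of $M^\circ_\phi$. He observed that one would follow from Casson's conjecture on volumes of angle structures, combined with \cite{FG}. Theorem \ref{D} gives such a bound unconditionally. The fact that it survives filling in the singular orbits is what lets us apply it to $PT(S)$.

The next result supplies the link with Teichm\"uller space.

\begin{mainthm}\label{E}
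There is an absolute constant $C$ such that $\|\phi\|_{WP}\le C\,h(\phi)$ for every pseudo-Anosov map $\phi$.
\end{mainthm}

For the upper bound in Theorem \ref{A} we must compare $PT(S)$ with a surface bundle. The two differ by surgery, so we need a drilling estimate. The estimates of \cite{Ag02,AST,Vi} concern geodesics and involve their lengths or tube radii. Singular orbits require no such hypothesis.

\begin{mainthm}\label{F}
There is an absolute constant $C$ such that $\vol(M_\phi^\circ)\le C\vol(M_\phi)$ for every pseudo-Anosov map $\phi$.
\end{mainthm}

\noindent{\bf Outline.} Section \ref{s:pre} collects background. Theorem \ref{D} is proved in Section \ref{s:hinge}, Theorems \ref{E} and \ref{C} in Section \ref{s:wp}, and Theorem \ref{F} in Section \ref{s:drill}. Section \ref{s:pairs} deduces Theorem \ref{A}, and Section \ref{s:ex} constructs the examples of Theorem \ref{B}.

\section{Preliminaries}\label{s:pre}

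\begin{center}
\emph{The letter $C$ denotes a positive absolute constant, which may change from line to line.}
\end{center}

\subsection{3-manifolds}
We identify a cusped manifold with its compactification by tori. We use three facts from \cite[Chapters 5 and 6]{Th1}. If $M$ is hyperbolic of finite volume, then $\vol(M)=v_3\|M\|$. Dehn filling does not increase $\|M\|$. The volumes of Dehn fillings of a hyperbolic $M$ converge to $\vol(M)$ when all the filling slopes go to infinity.

For a set $V$, let $C_*(V)$ be the real oriented chain complex of the full simplex on $V$, with its $\ell^1$-norm. A \emph{$3$-cocycle on $V$} is an alternating function $c\colon V^4\to\R$ that vanishes on boundaries.

Let $M$ be a compact oriented $3$-manifold whose boundary is a possibly empty union of tori. Let $\Lambda\subset M$ be a link, and let $\tau$ be an ideal triangulation of $M\setminus(\Lambda\cup\partial M)$. Let $V$ be the set of components of the preimage of $\Lambda\cup\partial M$ in the universal cover $\widetilde M$. A lift of a tetrahedron of $\tau$ has its four vertices in $V$. For a $\pi_1(M)$-invariant $3$-cocycle $c$ on $V$, we write $c(\tau)$ for the sum of its values on the positively oriented tetrahedra of $\tau$. The following is a form of the standard duality between bounded cohomology and simplicial volume.

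\begin{lem}\label{dual}
We have $|c(\tau)|\le\|c\|_\infty\|M\|$.
\end{lem}

\begin{proof}
In $\widetilde M$, collapse to a point each component of the preimage of a regular neighborhood of $\Lambda\cup\partial M$. The quotient is triangulated by the lift of $\tau$, with vertex set $V$. Choose an equivariant, discontinuous function $r\colon\widetilde M\to V$ sending each point to a vertex of the open cell that contains its image. Applying $c$ to the $r$-images of the vertices of singular simplices gives a cocycle on $(M,\partial M)$ of norm at most $\|c\|_\infty$.

Evaluate this cocycle on a triangulation of $M$ that subdivides the truncated tetrahedra of $\tau$. By the oriented form of Sperner's lemma, the simplices in a truncated tetrahedron contribute the value of $c$ on its four vertices. The other simplices contribute zero. So the value on the fundamental class is $c(\tau)$.
\end{proof}

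\subsection{Surfaces}
We refer to \cite{Wo03} for the Weil--Petersson metric on $\T(S)$. The norm of a tangent vector at $X$ is the least $L^2$-norm, for the hyperbolic area form, of a Beltrami differential representing it. By the Schwarz lemma, filling in punctures therefore gives a $1$-Lipschitz map $\T(S^\circ)\to\T(S)$, and this map does not increase the length of any curve.

The completion of $\T(S)$ is CAT(0), so $\|\phi\|_{WP}=\lim_j d_{WP}(X,\phi^jX)/j$ for every $X$. The closure of a stratum $\T_\gamma$ is convex, and is isometric to the product of the completed Teichm\"uller spaces of the components of $S\setminus\gamma$. Twists about components of $\gamma$ fix it pointwise. Wolpert \cite[Corollary 4.10]{Wo08} proved that
\begin{equation}\label{eq:wolpert}
d_{WP}(X,\T_\gamma)\le C\sqrt{\ell_X(\gamma)},
\end{equation}
where $\ell_X(\gamma)$ is the total length of the multicurve $\gamma$.

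\subsection{Flows and veering triangulations}\label{ss:veer}
Let $M$ be as in Theorem \ref{D} and put $G=\pi_1(M)$. The orbit space $\OO$ of the lifted flow is a plane. The group $G$ acts on it, preserving the orientation and two transverse singular foliations, which we call \emph{vertical} and \emph{horizontal} \cite{FM}. Let $V\subset\OO$ be the set of singular points. A \emph{rectangle} is an embedded product of two compact intervals, foliated by leaf segments in the standard way, with no singular point in its interior. We need the following facts, for which see \cite[Section 4]{LMT}.

\begin{enumerate}
\item[(O1)] A leaf contains at most one singular point, and a vertical leaf meets a horizontal leaf at most once. The vertical leaf $W(x)$ and the horizontal leaf $H(x)$ through $x\in V$ each consist of $k\ge3$ properly embedded rays, or \emph{prongs}, which alternate around $x$. The stabilizer of an open prong is infinite cyclic and acts on it by translations.
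\item[(O2)] Every rectangle lies in a maximal one. A maximal rectangle has exactly one singular point in the interior of each side. The group $G$ acts freely on the maximal rectangles. The finitely many orbits are the tetrahedra of an ideal triangulation $\tau$ of the complement of the singular orbits, the \emph{veering triangulation}.
\end{enumerate}

A rectangle can be \emph{drawn} in the plane in two ways that respect the orientation and the two foliations. They differ by a half-turn. Given a drawing of a maximal rectangle, call its left, bottom, top and right singular points $\vL,\vB,\vT,\vR$. These are the vertices of the tetrahedron. The orderings $(\vL,\vB,\vT,\vR)$ from the two drawings have the same parity, and they orient $\tau$ coherently. We give $M$ this orientation. The tetrahedron is a \emph{hinge} if the slopes of the diagonals $\vL\vR$ and $\vB\vT$ have opposite signs.

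Now let $\phi$ be a pseudo-Anosov map with dilatation $\lambda$. The maximal rectangles in the completed universal cover of $S^\circ$ define the veering triangulation of $M_\phi^\circ$ in the same way. Let $g_t$ be the flat metric obtained from one adapted to $\phi$ by applying $\operatorname{diag}(e^{-t},e^t)$. By \cite[Section 2]{Gu16}, there are ideal triangulations $\Delta_t$ of $S^\circ$ by saddle connections with the following properties.
\begin{enumerate}
\item[(D1)] Each triangle of $\Delta_t$ is inscribed in an immersed $g_t$-square with horizontal and vertical sides and no puncture in its interior.
\item[(D2)] As $t$ varies, $\Delta_t$ changes by flips that exchange the two diagonals of a maximal rectangle. The map $\phi$ shifts $t$ by $\pm\log\lambda$, and each period contains one flip for each tetrahedron of $M_\phi^\circ$.
\end{enumerate}

On each cusp torus of $M^\circ_\phi$, the horizontal prongs sweep out a family of parallel curves, the \emph{degeneracy curves}. Call a slope \emph{admissible} if its total intersection number with this family is at least three. If every cusp is filled along an admissible slope, then the suspension flow extends to a pseudo-Anosov flow whose singular orbits are the cores of the fillings. This is Fried's surgery \cite{Fr}; see also \cite[Section 5]{AT}. The flow is unchanged off the cores, so it has no perfect fits and has the same veering triangulation.

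\section{Hinges and simplicial volume}\label{s:hinge}

In this section $M$, $G$, $\OO$, $V$ and $\tau$ are as in Section \ref{ss:veer}, and $h$ is the number of hinges of $\tau$. We construct an invariant cocycle $c$ on $V$ with $\|c\|_\infty\le4$ and $c(\tau)=h$.

\subsection{Sectors and corners}
A \emph{sector} at $x\in V$ is a component $\s$ of $\OO\setminus W(x)$. It contains one open horizontal prong $\rho_\s$ of $x$. Let $\s^+$ be the next sector at $x$ in the counterclockwise direction. There are at least three sectors at $x$, so $\s^{++}\neq\s$, and two sectors at $x$ are adjacent along at most one prong.

Let $y\ne z$ be singular points. The complement of the sector at $y$ containing $z$ is connected and misses $W(z)$. It therefore lies in the sector at $z$ containing $y$. This has two consequences.

First, any two sectors are nested, are disjoint, or together cover $\OO$.

Second, fix $p\in V$. For $y\in V\setminus\{p\}$, let the \emph{shadow} $\Omega_p(y)$ be the complement of the sector at $y$ containing $p$. Then any two shadows are nested or disjoint. Write $y\preceq z$ if $z\in\Omega_p(y)$, or equivalently if $\Omega_p(z)\subseteq\Omega_p(y)$. This is a partial order on $V\setminus\{p\}$, the \emph{order based at $p$}, and the predecessors of any point are totally ordered. If $y\prec z$, then $\Omega_p(z)$ lies in a single sector at $y$.

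A \emph{corner} of a sector $\s$ at $x$ is a singular point $u\in\s$ such that $x$ and $u$ are opposite vertices of a rectangle, denoted $[x,u]$. Its \emph{foot} is the point $\bar u=W(u)\cap\rho_\s$. Drawing $\rho_\s$ pointing to the right, we call $u$ an \emph{upper} or a \emph{lower} corner according to its side of $\rho_\s$. We order the corners by their feet, moving away from $x$. The shadows $\Omega_x(u)$ lie in $\s$ and decrease in this order. The next lemma is a form of Gu\'eritaud's description of the ladders in the link of a cusp \cite{Gu16}.

\begin{lem}\label{corners}
The corners of a sector form a bi-infinite periodic sequence containing both upper and lower corners. Moreover, $h$ is the number of $G$-orbits of pairs $(\s,u)$ such that $u$ is an upper corner of $\s$ and the next corner is lower. In particular, $h$ is at least the number of $G$-orbits of sectors.
\end{lem}

\begin{proof}
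Extending $[x,u]$ vertically gives a unique drawn maximal rectangle $Q$ with $\vL=x$ and $\vR=u$. This is a bijection between pairs $(\s,u)$ and drawn maximal rectangles. Each sector occurs, since a small rectangle with $x$ in the interior of its left side extends to a maximal one. The points $\vT$ and $\vB$ are an upper and a lower corner of $\s$. Together with (O1) and (O2), this proves the first assertion.

In fact $\vT$ is the last upper corner before $u$. An upper corner $u'$ between them would lie above $Q$, and $[x,u']$ would contain $\vT$ in its interior. Likewise $\vB$ is the last lower corner before $u$. So the predecessor of $u$ is upper exactly when $\vB\vT$ has positive slope, while $u$ is upper exactly when $\vL\vR$ has positive slope. Thus $Q$ is a hinge exactly when $u$ and its predecessor are on different sides of $\rho_\s$.

There are $2h$ orbits of drawn hinges. In a periodic sequence, half of the changes of side go from upper to lower.
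\end{proof}

\begin{lem}\label{prong}
Let $Q$ be a drawn rectangle with a singular point $y$ on its closed bottom side, and let $\s$ be a sector at $x\ne y$. Suppose that $W(x)$ crosses the interior of $Q$, with $\s^+$ on its left and $\s$ on its right. Then $\rho_\s$ misses the prong of $y$ that runs upward in $Q$.
\end{lem}

\begin{proof}
The prong of $x$ that crosses $Q$ points upward, since otherwise we would have $\s=\s^{++}$. So it starts below $Q$ and crosses $H(y)$ exactly once, on entering $Q$. Hence $x$ and the interior of $Q$ lie in different components of $\OO\setminus H(y)$. The prong $\rho_\s$ stays in the first of these components, and the open prong of $y$ stays in the second.
\end{proof}

\subsection{The cocycle}
Let $\s$ be a sector at $x$. For $p\in V\setminus\s^+$, put
\[
\nu(p)=\{u \mid u\text{ is a lower corner of }\s\text{ and }p\in\Omega_x(u)\}.
\]
These sets are totally ordered by inclusion. Define an alternating function $b_\s$ on $V^3$ as follows. It vanishes unless exactly one argument lies in $\s^+$. For $p_0\in\s^+$ and $p_1,p_2\notin\s^+$, the value $b_\s(p_0,p_1,p_2)$ is $-1$, $0$ or $1$ according as $\nu(p_1)$ is smaller than, equal to or larger than $\nu(p_2)$. Put $c_\s=\delta b_\s$.

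Say that $\s$ \emph{detects} the ordered tuple $(p_0,p_1,p_2,p_3)$ if $p_0$ is its only entry in $\s^+$ and $\nu(p_1)\subsetneq\nu(p_2)\subsetneq\nu(p_3)$. When $p_0$ is the only entry in $\s^+$, we have
\[
c_\s(p_0,p_1,p_2,p_3)=-b_\s(p_0,p_2,p_3)+b_\s(p_0,p_1,p_3)-b_\s(p_0,p_1,p_2).
\]
This is $1$ on a detected tuple, and is $0$ if two values of $\nu$ agree. When exactly two entries lie in $\s^+$, the two possibly nonzero terms of $\delta b_\s$ cancel. In the remaining cases all terms vanish. So $c_\s$ equals $1$ on detected tuples and vanishes on tuples that have no detected reordering.

Suppose that $\s$ detects $(p_0,p_1,p_2,p_3)$. Then $p_3\in\s$, and $\Omega_x(u)=\Omega_{p_0}(u)$ for every corner $u$ of $\s$. Thus there are lower corners $u,w$ of $\s$ such that, in the order based at $p_0$,
\begin{equation}\label{eq:detect}
x\prec u\prec w\preceq p_3,\qquad x\preceq p_1,\quad u\not\preceq p_1,\qquad u\preceq p_2,\quad w\not\preceq p_2 .
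\end{equation}

\begin{lem}\label{unique}
An ordered tuple is detected by at most one sector.
\end{lem}

\begin{proof}
Suppose that $\s\ne\s'$ both detect it, with data $x,u,w$ and $x',u',w'$ as in \eqref{eq:detect}. All six points precede $p_3$, so any two are comparable. Both sectors contain $p_3$, so $x\ne x'$, and we may assume that $x\prec x'$. Since $x'\preceq p_1$ and $u\not\preceq p_1$, we have $x'\prec u$. Since $u\preceq p_2$ and $w'\not\preceq p_2$, we have $u\prec w'$. In summary,
\[
x\prec x'\prec u,\qquad u\prec w\preceq p_3,\qquad u\prec w'\preceq p_3 .
\]

Draw $Q=[x,u]$ with $x$ at the top left and $u$ at the bottom right. The top side of $Q$ runs from $x\in\s'^+$ to $\bar u\in\Omega_{p_0}(u)\subset\s'$. So $W(x')$ crosses $Q$ with $\s'^+$ on its left and $\s'$ on its right. By Lemma \ref{prong}, $\rho_{\s'}$ misses the prong of $u$ through $\bar u$.

On the other hand, $\rho_\s$ and $\rho_{\s'}$ both start in the sector at $u$ containing $p_0$. They reach $\bar w$ and $\bar w'$ respectively, and both of these points lie in the sector at $u$ containing $p_3$. Each of the two rays meets $W(u)$ only once, so each crosses a prong shared by these two sectors. There is at most one such prong, and $\rho_\s$ crosses it at $\bar u$. This is a contradiction.
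\end{proof}

\begin{cor}\label{bounded}
The sum $c=\sum_\s c_\s$ is a $G$-invariant $3$-cocycle on $V$ with $\|c\|_\infty\le4$.
\end{cor}

\begin{proof}
By Lemma \ref{unique} the sum is finite on each tuple, so $c$ is a cocycle. It is invariant because $G$ preserves the orientation and the foliations of $\OO$.

If $(p_0,p_1,p_2,p_3)$ is detected, then a sector at $u$ contains $p_0,p_1$ and misses $p_2,p_3$. Any two sectors are nested, are disjoint or cover $\OO$, so at most one partition of four given points into two pairs arises in this way. Hence at most eight orderings of the four points are detected, and at most four of each parity. Now apply Lemma \ref{unique}.
\end{proof}

\begin{lem}\label{evaluate}
We have $c(\tau)=h$.
\end{lem}

\begin{proof}
Suppose that a sector $\s$ at $x$ detects an ordering $(p_0,p_1,p_2,p_3)$ of the singular points of a maximal rectangle $Q$. Draw $Q$ with $p_0$ to the left of $p_3$. A vertical leaf meets $Q$ in at most one vertical segment. Of the four points, the shadows of $x$, $u$ and $w$ contain exactly $\{p_1,p_2,p_3\}$, $\{p_2,p_3\}$ and $\{p_3\}$. So $p_0,p_1,p_2,p_3$ run from left to right. In particular $p_0=\vL$, $p_3=\vR$, and $\vB$ is one of $p_1\prec p_2$. Both $p_2$ and $w$ precede $p_3$, so \eqref{eq:detect} gives $x\preceq\vB\prec w$.

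The leaf $W(x)$ crosses $Q$ with $\s^+$ on its left and $\s$ on its right. Suppose that $x\neq\vB$. On its way to $\bar w$, the ray $\rho_\s$ passes from the sector at $\vB$ containing $\vL$ to the one containing $\vR$. It must then cross the prong of $\vB$ that runs upward in $Q$, contrary to Lemma \ref{prong}. Hence $x=\vB$, and $x\preceq p_1$ forces $p_1=\vB$. So the detected ordering is $(\vL,\vB,\vT,\vR)$, which is positive. Moreover $\vB$ is to the left of $\vT$, and $\s$ is the sector at $\vB$ containing $\vR$.

Conversely, take a drawn maximal rectangle with $\vB$ to the left of $\vT$, and let $\s$ be the sector at $\vB$ containing $\vR$. Then $\vL\in\s^+$ and $\vT$ is an upper corner of $\s$. Every pair consisting of a sector and an upper corner arises exactly once in this way, as one sees by extending $[\vB,\vT]$ horizontally. As in Lemma \ref{corners}, $\vR$ is the next upper corner after $\vT$. Now $\nu(\vB)$ is empty, while $\nu(\vT)$ and $\nu(\vR)$ consist of all lower corners before $\vT$ and $\vR$ respectively. So $\s$ detects $(\vL,\vB,\vT,\vR)$ exactly when the corner following $\vT$ is lower. By Lemma \ref{corners}, this happens for $h$ orbits of drawn rectangles.
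\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Lemma \ref{dual}, Corollary \ref{bounded} and Lemma \ref{evaluate}, we have $h=c(\tau)\le4\|M\|$.
\end{proof}

\begin{cor}\label{filling}
If $M$ is obtained from $M_\phi^\circ$ by filling some of the cusps along admissible slopes, then $h(\phi)\le4\|M\|$. In particular, $\vol(M_\phi)\ge v_3h(\phi)/4$.
\end{cor}

\begin{proof}
Fill the remaining cusps along admissible slopes as well. This does not increase simplicial volume, and Theorem \ref{D} applies to the result. The slopes that give $M_\phi$ are admissible, because each singularity of $\phi$ in $S$ has at least three prongs.
\end{proof}

\section{Hinges and Weil--Petersson distance}\label{s:wp}

In this section $S^\circ$ is a surface with at least one puncture and $n=|\chi(S^\circ)|$. An \emph{arc system} $D$ is a set of disjoint, pairwise non-isotopic essential arcs between punctures, up to isotopy. An ideal triangulation has $3n$ arcs, and we call $\df(D)=3n-|D|$ the \emph{deficiency} of $D$.

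For an ideal triangulation $\Delta$, let $X(\Delta)\in\T(S^\circ)$ be the surface glued from ideal triangles with zero shear. We abbreviate $d_{WP}(X(\Delta),X(\Delta'))$ to $d(\Delta,\Delta')$. The midpoints of the sides of an ideal triangle are less than $1$ apart, and in $X(\Delta)$ they match across edges. So for any multicurve $\gamma$,
\begin{equation}\label{eq:length}
\ell_{X(\Delta)}(\gamma)\le \iota(\gamma,\Delta),
\end{equation}
where $\iota$ is the geometric intersection number.

\subsection{Retriangulating polygons and annuli}
Moves made simultaneously in disjoint parts of a surface cost only the square root of their number. This idea comes from Cavendish and Parlier \cite{CP}.

\begin{lem}\label{flip}
If $\Delta'$ is obtained from $\Delta$ by flipping $k$ edges, no two of which lie in a common triangle, then $d(\Delta,\Delta')\le C\sqrt k$.
\end{lem}

\begin{proof}
We use Penner's $\lambda$-length coordinates for $\Delta$ \cite{Pe}. For $a\in[1,2]$, let $X_a$ have coordinate $a$ on the flipped edges and $1$ on the others. Then $X_1=X(\Delta)$, and $X_2=X(\Delta')$ by the Ptolemy relation. The surface $X_a$ is glued from triangles that do not depend on $a$ and from $k$ copies of one decorated ideal quadrilateral $Q_a$.

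Fix once and for all a smooth family of diffeomorphisms $Q_1\to Q_a$ as follows. On each side, the map is the isometry respecting the decoration. Far out in each spike, it has the form $(x,y)\mapsto(\kappa(a)x,y)$, in half-plane coordinates where the decorating horocycle is $y=1$. Extend these maps to $X_1\to X_a$ by the identity on the other triangles. By compactness, the resulting Beltrami differential representing $dX_a/da$ is bounded by an absolute constant. Its support has area at most $2\pi k$, so the path has speed at most $C\sqrt k$.
\end{proof}

\begin{defin}
An arc system is \emph{thin} if each complementary region is either an ideal polygon or an annulus with ideal vertices on both boundary components. In either case the region contains no puncture in its interior. Any arc system containing a thin one is thin.
\end{defin}

\begin{lem}\label{retri}
If the triangulations $\Delta$ and $\Delta'$ contain a thin system $D$ with $\df(D)\le k$, where $k\geq1$, then $d(\Delta,\Delta')\le Ck^{2/3}$.
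\end{lem}

\begin{proof}
Any two triangulations of a convex $j$-gon are related by at most $C\log j$ rounds of simultaneous flips \cite{GHNPU}; see also \cite{BCGMW}. Rounds in different polygons can be run in parallel. So by Lemma \ref{flip}, retriangulating a family of polygons with at most $k$ diagonals in total moves $X(\Delta)$ by at most $C\sqrt k\log(2k)$.

In each annular region $P$ of $D$, choose arcs $a\in\Delta$ and $a'\in\Delta'$ that join the two boundary components. The polygon $P\setminus a$ has a diagonal or side $a''$ with the same ideal vertices in $P$ as $a'$. Then $a''$ differs from $a'$ by a power of the twist about the core of $P$. Retriangulate all the polygons $P\setminus a$ so as to include $a''$. Next retriangulate all the polygons $P\setminus a''$ and all the polygonal regions of $D$. In this way we reach $T\Delta'$, where $T$ is a multitwist about the union $\gamma$ of the cores.

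The multicurve $\gamma$ meets each arc of $\Delta'\setminus D$ at most once. By \eqref{eq:length} and \eqref{eq:wolpert},
\[
d(T\Delta',\Delta')\le2\,d_{WP}(X(\Delta'),\T_\gamma)\le C\sqrt k .
\]
The total distance is at most $C\sqrt k\log(2k)\le Ck^{2/3}$.
\end{proof}

\subsection{Paths of thin systems}
A \emph{path of length $m$} is a sequence $D_0,\dots,D_m$ of thin systems, each obtained from the previous one by adding or deleting at most one arc. Its \emph{deficiency} is $\df(\bigcap_iD_i)$. A single step may cut a very large polygon in two, so we do not estimate the steps one at a time. Instead we confine each stretch of the path to a subsurface whose size is proportional to the length of the stretch.

\begin{lem}\label{compress}
For every path of length $m\geq1$ there is an arc system $E$ such that $D_0\cup E,\dots,D_m\cup E$ is a path of deficiency at most $8m$.
\end{lem}

\begin{proof}
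Let $A$ be the set of arcs that are added or deleted at some step, so that $|A|\le m$. Let $E$ be maximal among arc systems that contain $\bigcap_i D_i$ and cross no arc of $A$. The systems $D_i\cup E$ form a path, and it suffices to prove that $\df(E)\le8m$.

Let $Y$ range over the complementary regions of $E$ that are not triangles. Let $v(Y)$ be the number of ideal vertices on the boundary of $Y$, and $b(Y)$ the number of boundary components. Triangulating $Y$ takes $v(Y)-3\chi(Y)$ arcs, so $\df(E)=\sum_Y(v(Y)-3\chi(Y))$.

By maximality each $Y$ contains an arc of $A\setminus E$, so there are at most $m$ such regions. Cutting them along the at most $m$ arcs of $D_0\setminus E$ leaves disks and annuli. Therefore
\[
\sum_Y\chi(Y)\ge-m\qquad\text{and}\qquad\sum_Yb(Y)\le\sum_Y(2-\chi(Y))\le3m .
\]
Consider an ideal vertex of $Y$ that is not the only one on its boundary component. Some arc of $A\setminus E$ must end there. Otherwise the arc that cuts off a triangle at this vertex could be added to $E$. Hence $\sum_Y v(Y)\le2m+3m$, and $\df(E)\le8m$.
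\end{proof}

\begin{prop}\label{paths}
If $D_0,\dots,D_m$ is a path and $\Delta\supseteq D_0$, $\Delta'\supseteq D_m$ are triangulations, then $d(\Delta,\Delta')\le C(m+n^{2/3})$.
\end{prop}

\begin{proof}
Let $f(m)$ be the supremum of $d(\Delta,\Delta')$ over all such data for which the path has length $m$ and deficiency at most $8m$. Lemma \ref{retri} gives $f(1)\le C$.

Take a path of length $2m$ and deficiency at most $16m$. Apply Lemma \ref{compress} to its two halves, obtaining $E_1$ and $E_2$. Choose triangulations
\[
\Delta^1\supseteq D_0\cup E_1,\quad \Delta^2\supseteq D_m\cup E_1,\quad \Delta^3\supseteq D_m\cup E_2,\quad \Delta^4\supseteq D_{2m}\cup E_2 .
\]
Then $d(\Delta^1,\Delta^2)$ and $d(\Delta^3,\Delta^4)$ are at most $f(m)$. The pairs $(\Delta,\Delta^1)$, $(\Delta^2,\Delta^3)$ and $(\Delta^4,\Delta')$ share the thin systems $D_0$, $D_m$ and $D_{2m}$ respectively, each of deficiency at most $16m$. By Lemma \ref{retri},
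\[
f(2m)\le2f(m)+Cm^{2/3}.
\]
Consequently $f(2^j)/2^j\le f(1)+C\sum_{i\ge0}2^{-i/3}\le C$ for all $j$.

Given an arbitrary path, repeat its last term until its length is a power of two, and apply Lemma \ref{compress}. Passing from $\Delta$ and $\Delta'$ to triangulations that contain the ends of the new path costs at most $Cn^{2/3}$, by Lemma \ref{retri}.
\end{proof}

Now let $\phi$ be pseudo-Anosov, and let $\Delta_t$ be the triangulations of Section \ref{ss:veer}.

\begin{prop}\label{layers}
If $m$ of the flips between $\Delta_t$ and $\Delta_{t'}$ come from hinges, then $d(\Delta_t,\Delta_{t'})\le C(m+n^{2/3})$.
\end{prop}

\begin{proof}
Perform the flips one at a time. By (D1), each triangle that occurs is inscribed in a rectangle, with exactly one vertex, its \emph{apex}, at a vertex of the rectangle. The slopes of the two sides at the apex have the same sign. The third side, the \emph{base}, has slope of the opposite sign. For each triangulation $\Delta$ in the sequence, let $D(\Delta)$ be the set of edges that are the base of at least one triangle.

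We claim that $D(\Delta)$ is thin. Each triangle has at most two sides outside $D(\Delta)$, so a complementary region is a chain or a cycle of triangles. A chain is a polygon. A cycle is an annulus with ideal vertices on both sides, unless its triangles encircle a puncture that is the apex of all of them. This cannot happen, because the angle at an apex contains no prong.

Consider the flip in a maximal rectangle. The sides $\vL\vT$ and $\vB\vR$ have positive slope, and the sides $\vL\vB$ and $\vT\vR$ have negative slope. For either diagonal, the bases of the two adjacent triangles are the two sides whose sign is opposite to that of the diagonal. So a flip that is not a hinge leaves $D(\Delta)$ unchanged. A hinge changes it from $D$ to $D'$ by adding at most two of the four sides and deleting at most two. Going through $D\cup D'$, this is a path of length at most four. Proposition \ref{paths} now applies.
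\end{proof}

\begin{proof}[Proof of Theorems \ref{E} and \ref{C}]
By (D2) and Proposition \ref{layers}, we have $d(\Delta_0,\phi^j\Delta_0)\le C(jh(\phi)+n^{2/3})$. Project to $\T(S)$, divide by $j$ and let $j\to\infty$. This proves Theorem \ref{E}. Theorem \ref{C} follows by Corollary \ref{filling}.
\end{proof}

\section{Drilling the singular orbits}\label{s:drill}

We prove Theorem \ref{F} by transferring the volume cocycle of $M_\phi^\circ$ to $M_\phi$, with an absolute bound on its norm.

Let $\overline X$ be the completion of the universal cover of $S$ in the flat metric of $\phi$. Let $V\subset\overline X$ consist of the cone points, whose angles are at least $3\pi$, and the completion points, whose angles are infinite. The space $\overline X$ is CAT(0), and a geodesic between points of $V$ is a finite chain of saddle connections. The group $G=\pi_1(M_\phi)$ acts by affine maps, so it preserves geodesics. It is torsion-free and no nontrivial element fixes a saddle connection. Hence it acts freely on the finite subsets of $V$ with at least two elements.

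Let $J=\pi_1(\overline X\setminus V)$, a free group. It is the kernel of $\pi_1(M_\phi^\circ)\to G$. Let $V^\circ\subset\partial\mathbb H^3$ be the set of parabolic points of $M_\phi^\circ$. These correspond to the completion points of the universal cover of $\overline X\setminus V$, and $V^\circ/J=V$. The stabilizer in $J$ of a point of $V^\circ$ is trivial or is generated by a \emph{meridian}, that is, a loop around a cone point. Meridians of distinct cone points are linearly independent in $H_1(J;\R)$.

Let $\A_*=C_*(V^\circ)_J$ be the complex of coinvariants, on which $G$ acts. An arc in $\overline X\setminus V$ between distinct points of $V$ determines a generator of $\A_1$. We call the generators of $\A_2$ \emph{triangles}.

A triangle whose vertices are distinct in $V$ is determined by its three sides. Indeed, suppose that $(p,q,r)$ and $(p,q,r')$ have the same sides. Then $r'=j_pr=j_qr$, where $j_p,j_q\in J$ fix $p$ and $q$ respectively. So $j_q^{-1}j_p$ fixes $r$, and the independence of meridians forces $j_p=j_q=1$.

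\begin{lem}\label{acyclic}
Let $H\le J$, and let $U\subseteq V^\circ$ be a nonempty $H$-invariant set such that $U/H\to V$ is injective. Then $C_*(U)_H$ has no homology in degrees $2$ and $3$. In particular, this holds for $\A_*$.
\end{lem}

\begin{proof}
Let $I$ be the kernel of the augmentation $\R U\to\R$. The torsion-free group $H$ acts freely on the finite subsets of $U$ with at least two elements. So $C_{*+1}(U)$ is a free resolution of $I$, and the groups in question are $H_1(H;I)$ and $H_2(H;I)$. The second vanishes because $H$ is free. By the long exact sequence and Shapiro's lemma, the first is the kernel of
\[
\bigoplus_{u\in U/H}H_1(\operatorname{Stab}_H(u);\R)\longrightarrow H_1(H;\R).
\]
This kernel is zero by the independence of meridians.
\end{proof}

\subsection{Pushing geodesics off the singularities}
Where a geodesic passes through a cone point, there are at least two prongs on each side of it and at least six in total, counting both foliations. Call the side with fewer prongs the \emph{preferred} side. Ties are broken by a $G$-equivariant choice depending only on the two saddle connections involved. This is possible because $G$ acts freely on such pairs. At a completion point only one side has finite angle, and that side is preferred. Note that a side with exactly two prongs is always preferred.

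For distinct $p,q\in V$, push the geodesic from $p$ to $q$ off each intermediate point of $V$ toward the preferred side. Call the resulting arc $\gamma_{pq}$. More generally, call an arc \emph{tame} if it is obtained in the same way, except that the other side is used at no more than two points. Setting $\Phi_1(p,q)=\gamma_{pq}$ defines an equivariant map $\Phi_1\colon C_1(V)\to\A_1$.

\begin{lem}\label{triangle}
For distinct $p,q,r\in V$, the chain $\gamma_{pq}+\gamma_{qr}+\gamma_{rp}$ is the boundary of a signed sum of at most eleven triangles with tame sides.
\end{lem}

\begin{proof}
If $v\in V$ is an intermediate point of the geodesic from $p$ to $q$, then $\gamma_{pv}$, $\gamma_{vq}$ and $\gamma_{pq}$ are the sides of a triangle. So we may subdivide an arc at the cost of one triangle.

The two geodesics leaving $p$ agree up to a point $p'\in V$ and do not meet again. Define $q'$ and $r'$ similarly. Subdividing at these points costs at most six triangles, and the common initial segments then cancel. If $p'=q'=r'$, nothing remains. Otherwise the geodesics joining $p',q',r'$ form a simple closed curve, which bounds a disk $P$. Write $\theta$ for the angle of $P$ at a point. The Gauss--Bonnet formula reads
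\[
\sum_{p',q',r'}\theta+\sum_{\text{other boundary vertices}}(\theta-\pi)+\sum_{\text{interior cone points}}(\theta-2\pi)=\pi .
\]
All terms are nonnegative and the first three are positive. An interior cone point would contribute at least $\pi$, so there are none.

The same formula shows that the unoriented tangent line to $\partial P$ turns monotonically through a total angle of $\pi$. It turns by $\theta$ at $p',q',r'$ and by $\theta-\pi$ at the other vertices. So it passes once through the horizontal direction and once through the vertical direction. At a vertex other than $p',q',r'$, the number of prongs pointing into $P$ is two plus the number of these passages that occur there. Hence the inner side is preferred at all but at most two such vertices.

Subdivide at the exceptional vertices, at the cost of at most two more triangles. What remains is a closed chain of at most five arcs, all lying in $P$. Since $P\setminus V$ is simply connected, this chain lifts to a closed polygon with vertices in $V^\circ$. It therefore bounds a sum of at most three triangles. Their sides are shortest paths in $P$, pushed into $P$. These paths are geodesics of $\overline X$, and the push is to the preferred side except at the two exceptional vertices. So the sides are tame.
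\end{proof}

\begin{lem}\label{fill}
Let $z\in\A_2$ be a cycle that is a signed sum of at most $44$ triangles with tame sides. Then $z$ is the boundary of a chain of norm at most $C$.
\end{lem}

\begin{proof}
Draw the sides with their detours along circles of one small radius $\epsilon$. Two geodesics of $\overline X$ meet in a connected set. Along a common segment, the corresponding tame arcs coincide except near its two ends and near at most four other points. So any two sides meet in a bounded number of points and segments.

Truncate the sides at distance $\epsilon/2$ from their endpoints. For each endpoint $v$, add the circle of radius $\epsilon/2$ about $v$. If the angle at $v$ is infinite, add only an arc of this circle that contains all the loose ends. The result is a graph in $\overline X\setminus V$ with a bounded number of edges. By treating its components separately, we may assume that it is connected. Add all complementary disks that contain no point of $V$, and call the resulting complex $Y$.

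Every bounded complementary region of $Y$ in the plane contains a point of $V$, so $\pi_1(Y)\to J$ is injective. Choose a lift $\widetilde Y$ to the universal cover of $\overline X\setminus V$, with stabilizer $H\cong\pi_1(Y)$. Let $U\subset V^\circ$ be the set of centers of the lifts in $\widetilde Y$ of the added circles and arcs. Then $U/H\to V$ is injective. Each triangle of $z$ has a representative whose sides lie in $\widetilde Y$. Homotopic tame arcs coincide, by the independence of meridians, so these representatives form a cycle $z'\in C_2(U)_H$ that maps to $z$. By Lemma \ref{acyclic}, $z'$ is a boundary.

Since a triangle is determined by its sides, the triple $(H,U,z')$ is determined up to isomorphism by finite combinatorial data: the complex $Y$, the added circles and arcs, and the edge paths forming the sides of each signed triangle. These data have bounded size. So there are only finitely many possible triples, independently of $S$ and $\phi$. Choose a chain bounded by $z'$ for each of them, and let $C$ be the largest of their norms.
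\end{proof}

\begin{proof}[Proof of Theorem \ref{F}]
The $G$-modules $C_2(V)$ and $C_3(V)$ are free. Applying Lemma \ref{triangle} to orbit representatives gives an equivariant map $\Phi_2\colon C_2(V)\to\A_2$ with $\partial\Phi_2=\Phi_1\partial$. Lemma \ref{fill} then gives an equivariant map $\Phi_3\colon C_3(V)\to\A_3$ of norm at most $C$ with $\partial\Phi_3=\Phi_2\partial$.

The signed volume of ideal tetrahedra in $\mathbb H^3$ defines a $G$-invariant functional $\operatorname{Vol}$ on $\A_3$, of norm at most $v_3$. It vanishes on boundaries, and hence on all cycles by Lemma \ref{acyclic}. So $c=\operatorname{Vol}\circ\,\Phi_3$ is an invariant $3$-cocycle on $V$ with $\|c\|_\infty\le Cv_3$.

Let $\tau$ be the veering triangulation of $M_\phi^\circ$. A lifted tetrahedron gives a generator $\sigma^\circ\in\A_3$, with image $\sigma\in C_3(V)$. Its faces are flat triangles bounded by saddle connections, so the construction in Lemma \ref{triangle} gives $\Phi_2\partial\sigma=\partial\sigma^\circ$. Thus $\Phi_3\sigma-\sigma^\circ$ is a cycle, and $c(\sigma)=\operatorname{Vol}(\sigma^\circ)$. The signed volumes of the straightened tetrahedra of $\tau$ add up to $\vol(M_\phi^\circ)$. By Lemma \ref{dual}, with $\Lambda$ the union of the singular orbits,
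\[
\vol(M_\phi^\circ)=c(\tau)\le Cv_3\|M_\phi\|=C\vol(M_\phi).\qedhere
\]
\end{proof}

\section{Bounds for filling pairs and proof of Theorem \ref{A}}\label{s:pairs}

Let $(\alpha,\beta)$ be a filling pair in minimal position. The cellulation of $S$ dual to $\alpha\cup\beta$ has one square for each crossing. Make each of these a unit square. The center of a complementary $2k$-gon then has cone angle $k\pi$. Let $S^\circ$ be $S$ punctured at the centers of the complementary disks with $k\ge3$, and put $n=|\chi(S^\circ)|\ge|\chi(S)|$. By Gauss--Bonnet, the sum of $k$ over all punctures of $S^\circ$ is $2n$.

As in \cite{CRY}, the flat structure trivializes $PT(S^\circ)$ as $S^\circ\times\R P^1$, with $\widehat\alpha$ and $\widehat\beta$ lying in two different levels. The manifold
\[
N^\circ=PT(S^\circ)\setminus(\widehat\alpha\cup\widehat\beta)
\]
is hyperbolic, since the pair fills $S^\circ$. We recover $\Nab$ from it by filling the cusps at the new punctures, along slopes that meet the $\R P^1$-fiber once.

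Each component of $\alpha$ or $\beta$ is the core of a flat cylinder of height one. No two components are parallel, so every boundary circle of these cylinders passes through a puncture of $S^\circ$. Let $K$ be a common multiple of all the circumferences that is at least twice the largest of them. Following Thurston \cite{Th2}, consider the affine multitwists $T_\alpha$ and $T_\beta$ with derivatives
\[
\begin{pmatrix}1&K\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\K&1\end{pmatrix}
\]
in the basis of unit vectors $e_\alpha,e_\beta$ tangent to $\alpha,\beta$. Their product $\phi_K=T_\alpha T_\beta$ is pseudo-Anosov, and its fully punctured surface is $S^\circ$. Its derivative is symmetric, with expanding eigenvector $(1,\sigma)$ and dilatation $\lambda=\sigma^{-2}$, where $\sigma^2+K\sigma=1$ and $0<\sigma<1/K$.

Surgery on a curve lying in a fiber, along the slope $1/j$ for the surface framing, changes the monodromy by $j$ twists about that curve. So $M^\circ_{\phi_K}$ is obtained from $N^\circ$ by filling the cusps of $\widehat\alpha\cup\widehat\beta$, along slopes that go to infinity with $K$.

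\begin{lem}\label{hingepair}
We have $2n\le h(\phi_K)\le 4\vol(\Nab)/v_3$.
\end{lem}

\begin{proof}
We first find the degeneracy curves at a puncture of angle $k\pi$. Identify the universal cover of its circle of directions with $\R$, measuring angles from a ray parallel to $\alpha$. The map $T_\alpha$ is isotopic to a multitwist supported near $\alpha$, through maps that fix the boundaries of the $\alpha$-cylinders. This isotopy determines a lift to $\R$ of the action of $T_\alpha$ on directions, and that lift fixes $\pi\mathbb Z$. In the same way, the lift of $T_\beta$ fixes $\pi/2+\pi\mathbb Z$. Both lifts send $[0,\pi/2]$ into itself, so their composition fixes the expanding direction in this interval. Therefore each of the $k$ horizontal prongs of $\phi_K$ is fixed, and sweeps out a curve isotopic to the $\R P^1$-fiber.

It follows that there are $2n$ orbits of horizontal prongs, and hence $2n$ orbits of sectors in any closed admissible filling. Lemma \ref{corners} gives $h(\phi_K)\ge2n$.

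At a new puncture, the slope that restores $PT(S)$ meets the degeneracy curves $k\ge3$ times, so it is admissible. Let $M$ be the result of filling $M_{\phi_K}^\circ$ along these slopes. Then $M$ is also a Dehn filling of $\Nab$. By Corollary \ref{filling}, $h(\phi_K)\le4\|M\|\le4\|\Nab\|$.
\end{proof}

Let $g_t$ and $\Delta_t$ be the metrics and triangulations associated to $\phi_K$, with $g_0$ the square-tiled metric. Put $t_0=\frac12\log(1/\sigma)=\frac14\log\lambda$.

\begin{lem}\label{short}
Each edge of $\Delta_{t_0}$ meets $\alpha$ at most once, and each edge of $\Delta_{-t_0}$ meets $\beta$ at most once.
\end{lem}

\begin{proof}
Let $\tan\theta=\sigma$. In the orthonormal eigenbasis, $e_\alpha=(\cos\theta,-\sin\theta)$ and $e_\beta=(\sin\theta,\cos\theta)$. So $e_\alpha$ has slope $-1$ at time $t_0$, and $e_\beta$ has slope $1$ at time $-t_0$. At these times each has length $\epsilon$, where $\epsilon^2=2\sin\theta\cos\theta<2/K$. We give the argument for $\alpha$; the one for $\beta$ is the same. In $g_{t_0}$, every $\alpha$-cylinder has height $1/\epsilon$ and circumference at most $K\epsilon/2<1/\epsilon$.

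Suppose that an edge meets $\alpha$ twice. Halfway between two consecutive intersection points, it crosses a line that runs along the boundary of a cylinder. By (D1), the edge lies in a square with no puncture in its interior. The line is parallel to a diagonal of this square, and the square has points at distance $1/(2\epsilon)$ from the line on both sides. The length of a chord parallel to a diagonal is twice its distance to the nearer end of the other diagonal. So the line crosses the interior of the square in a segment of length at least $1/\epsilon$. This segment is longer than the circumference of the cylinder, so it contains a puncture, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
\emph{Lower bound.} Let $X_\pm\in\T(S)$ be the images of $X(\Delta_{\pm t_0})$ under the map that fills in the new punctures. By Lemma \ref{short} and \eqref{eq:length}, both $\ell_{X_+}(\alpha)$ and $\ell_{X_-}(\beta)$ are at most $3n$. By \eqref{eq:wolpert}, $X_+$ and $X_-$ are within $C\sqrt n$ of $\T_\alpha$ and $\T_\beta$ respectively.

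The interval $[-t_0,t_0]$ is half a period, so it contains at most $h(\phi_K)$ hinge flips. Proposition \ref{layers} gives $d_{WP}(X_+,X_-)\le C(h(\phi_K)+n^{2/3})$. By Lemma \ref{hingepair},
\[
|\chi(S)|+d_{WP}(\T_\alpha,\T_\beta)\le C\big(n+h(\phi_K)\big)\le C\,h(\phi_K)\le C\vol(\Nab).
\]

\emph{Upper bound.} We let $K\to\infty$, as Brock and Bromberg \cite{BB} do for the punctured torus. By the behavior of volume under Dehn filling and by Theorem \ref{F},
\begin{equation}\label{eq:upper}
\vol(\Nab)\le\vol(N^\circ)=\lim_{K\to\infty}\vol(M_{\phi_K}^\circ)\le C\sup_K\vol(M_{\phi_K}).
\end{equation}
Let $X\in\T_\alpha$ and $Y\in\T_\beta$. Since $T_\alpha$ fixes $X$ and $T_\beta$ fixes $Y$,
\[
\|\phi_K\|_{WP}\le d_{WP}(Y,T_\alpha T_\beta Y)=d_{WP}(Y,T_\alpha Y)\le2\,d_{WP}(X,Y).
\]
Take the infimum over $X$ and $Y$, and combine this with \eqref{eq:BB} and \eqref{eq:upper}.
\end{proof}

\section{Examples and proof of Theorem \ref{B}}\label{s:ex}

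We first record that the upper bound by pants distance in \cite{CRY} also holds with an absolute constant. Write $d_{\mathcal P}$ for distance in the pants graph of $S$.

\begin{cor}\label{pants}
Let $(\alpha,\beta)$ be a filling pair in minimal position, and let $P_\alpha\supseteq\alpha$ and $P_\beta\supseteq\beta$ be pants decompositions. Then $\vol(\Nab)\le C\,d_{\mathcal P}(P_\alpha,P_\beta)$.
\end{cor}

\begin{proof}
Agol \cite[Corollary 2.4]{Ag03} proved that $\vol(M_\phi)\le2v_8\,d_{\mathcal P}(P,\phi P)$ for every pants decomposition $P$, where $v_8$ is the volume of a regular ideal octahedron. Since $T_\alpha$ fixes $P_\alpha$ and $T_\beta$ fixes $P_\beta$, we have $d_{\mathcal P}(P_\beta,\phi_KP_\beta)\le2\,d_{\mathcal P}(P_\alpha,P_\beta)$. Now apply \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $S$ be closed of genus $g\ge2$.

\emph{The first sequence.} Choose a one-holed torus $Y\subset S$. Let $f$ be a mapping class supported in $Y$ that acts on its homology by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $\alpha$ be a pants decomposition containing $\partial Y$ and the $(1,0)$-curve $a\subset Y$. Let $\beta$ be a pants decomposition containing a curve that fills $S$ together with $\partial Y$. Since $f$ fixes $\partial Y$, each $(\alpha,f^j\beta)$ is a filling pair.

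The decompositions $\alpha$ and $f\alpha$ differ by one elementary move, so $d_{\mathcal P}(\alpha,f^j\beta)\le j+d_{\mathcal P}(\alpha,\beta)$. By Corollary \ref{pants}, the volume for the $j$-th pair is at most $Cj$ once $j$ is large.

The strata of pants decompositions are single points. The closure of $\T_{\alpha\setminus a}$ is a convex copy of the completed Teichm\"uller space of the punctured torus. On it, $f$ acts with a translation length $\ell_0$ that does not depend on $S$ and is positive by \eqref{eq:BB}. Hence
\[
d_{WP}(\T_\alpha,\T_{f^j\beta})\ge d_{WP}(\T_\alpha,f^j\T_\alpha)-d_{WP}(\T_\alpha,\T_\beta)\ge j\ell_0-d_{WP}(\T_\alpha,\T_\beta),
\]
which is at least $j\ell_0/2$ once $j$ is large. Discarding finitely many terms gives the first sequence.

\emph{The second sequence.} Take the first sequence in genus two, with volumes $v_j$ and distances $d_j\to\infty$. Lift these pairs to $S$ by a covering of degree $g-1$. The lifts are filling pairs of multicurves, with volumes $(g-1)v_j$. Lifting multiplies Weil--Petersson lengths of paths by $\sqrt{g-1}$, so the new distances satisfy $d_j'\le\sqrt{g-1}\,d_j$. By the lower bound of Theorem \ref{A} in genus two,
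\[
(g-1)v_j\ge\frac{(g-1)\,d_j}{C}\ge\frac{\sqrt{g-1}\;d_j'}{C}.
\]
Finally, $d_j'\to\infty$ by the upper bound of Theorem \ref{A}.
\end{proof}

\end{document}
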